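# The Abel–Jacobi image of a very general Jacobian

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $g\ge4$. We prove that the first cohomology of $\mathcal M_g$ with coefficients in an irreducible symplectic local system of weight at least two is unchanged by every dominant base change. It follows that, for a very general curve $C$, the image of the Chow ring of $C^n$ in Deligne cohomology is generated by divisors, and that the Ceresa cycle generates the transcendental Abel–Jacobi image of the Jacobian. We also prove that the second Beauville component of a very general curve of genus 5 is not algebraically trivial, and deduce Polishchuk's conjecture on tautological relations for $g\le6$.

## 1. Introduction

We work over $\mathbb C$, and all Chow groups have rational coefficients. Let $C$ be a curve of genus $g$ with Jacobian $(J,\theta)$. Write $[C]=\sum_s C_{(s)}$ for the Beauville decomposition, so that $[n]_*C_{(s)}=n^{s+2}C_{(s)}$. Let $p_{s+1}\in CH^{s+1}(J)$ be the Fourier transform of $C_{(s)}$. The Abel–Jacobi invariant of $C_{(1)}$ is half that of the Ceresa cycle $C-C^-$.

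Beauville [Be] and Polishchuk [P1, P2] studied the tautological rings generated by these classes and by divisors, on $J$ and on symmetric powers of $C$. Two questions lie behind this work.

1. Does a very general curve give rise to any cycles that are not tautological?
2. Are the known relations among tautological cycles complete?

We answer the first question completely at the level of Deligne cohomology, and the second in Beauville levels at most two.

### Previous results

Ceresa [Ce] proved that $C_{(1)}$ is not algebraically trivial for very general $C$ of genus $g\ge3$. For $g=3$, Nori [N1] used isogenies to produce infinitely many independent classes from it.

Using Johnson's work [Jo], Hain [Ha] classified normal functions on Zariski open subsets of level covers of $\mathcal M_g$. Putman's theorem [Pu] extends the underlying cohomology computation to finite index subgroups containing the Johnson kernel. However, a cycle on a very general Jacobian is defined only over an unspecified ramified cover of $\mathcal M_g$. Nori's genus 3 classes arise on exactly such covers. Nori [N2] and Fakhruddin [Fa] treated arbitrary covers of $\mathcal A_g$ by Lie algebra cohomology. That method needs the period map to be dominant, which fails for $\mathcal M_g$ when $g\ge4$.

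On the second question, let $A(J)$ be the Chow ring modulo algebraic equivalence, and put
$$R_g=\mathbb Q[x_1,x_2,\dots]\Big/\bigcap_n\operatorname{im}\mathcal D^n,\qquad \mathcal D=-g\partial_1+\tfrac12\sum_{m,n\ge1}\tbinom{m+n}{m}x_{m+n-1}\partial_m\partial_n .$$
Give $x_i$ *level* $i-1$. Polishchuk [P1] showed that $x_i\mapsto p_i$ defines a map $R_g\to A(J)$, and conjectured that it is injective for very general $C$. For $g\le4$ this follows from Ceresa's theorem.

The conjecture implies that $C_{(s)}\neq0$ in $A(J)$ for $g\ge 2s+1$. This was asked by Colombo and van Geemen [CG] and is stated as a conjecture in [Vo]. For $s=2$ it was proved for $g\ge11$ by Fakhruddin [Fa]. Voisin [Vo] proved it for $g\ge(s+1)(s+2)/2$, which left $(s,g)=(2,5)$ as the first open case.

### New results

Let $\mathbb H$ be the variation of Hodge structure $H^1(C,\mathbb Q)$ on the stack $\mathcal M_g$. For a partition $\lambda$ with at most $g$ parts, let $V_\lambda$ be the irreducible representation of $Sp_{2g}$. Let $\mathbb V_\lambda\subset\mathbb H^{\otimes|\lambda|}$ be the associated variation, of weight $|\lambda|$.

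**Theorem A.** *Let $g\ge4$, and let $B\to\mathcal M_g$ be any dominant morphism from a smooth connected variety.*

*(a) If $|\lambda|\ge2$, then $H^1(\mathcal M_g,\mathbb V_\lambda)\to H^1(B,\mathbb V_\lambda)$ is an isomorphism. Thus $H^1(B,\mathbb V_\lambda)$ is spanned by the Ceresa class if $\lambda=(1^3)$, and is zero otherwise.*

*(b) $H^1(B,\mathbb H)$ is pure of type $(1,1)$.*

Applying this to étale covers gives a topological statement.

**Corollary.** *Let $\Gamma$ be any finite index subgroup of the mapping class group $\Gamma_g$, $g\ge4$, and let $|\lambda|\ge 2$. Then $H^1(\Gamma,V_\lambda)$ is $\mathbb Q$ for $\lambda=(1^3)$ and zero otherwise. In particular $H^1(\Gamma,\mathfrak{sp}_{2g})=0$, so the representation $\Gamma\to Sp_{2g}$ is infinitesimally rigid.*

**Theorem B.** *Let $C$ be a very general curve of genus $g\ge4$.*

*(a) For every $n$, the image of*
$$\bigoplus_{p,m}CH^p(C^n,m)\longrightarrow\bigoplus_{p,m}H^{2p-m}_{\mathcal D}(C^n,\mathbb Q(p))$$
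*is generated as a ring by divisor classes and by the classes of higher Chow cycles pulled back from $\operatorname{Spec}\mathbb C$.*

*(b) The image of $CH^p(J)$ in Deligne cohomology is spanned by $\theta^p$, $\theta^{p-1}\operatorname{Pic}^0(J)$ and $\theta^{p-2}p_2$. In particular, for $2\le p\le g-1$ the transcendental Abel–Jacobi image of $\operatorname{Griff}^p(J)$ has dimension exactly one.*

So the tautological ring of [P2, §4] has the same image in Deligne cohomology as the whole Chow ring of $J$. By Nori's construction, Theorems A and B fail for $g=3$.

**Theorem C.** *For a very general curve of genus $g\ge5$, the cycle $C_{(2)}$ is not algebraically trivial. For a very general curve of any genus, $R_g\to A(J)$ is injective in levels $\le2$. In particular, Polishchuk's conjecture holds for $g\le6$.*

The bound $g\ge5$ is optimal by [CG]. We do not prove Polishchuk's conjecture in levels $\ge3$. Theorem B says nothing about the kernel of the Abel–Jacobi map. Nori's conjecture [N2] that this map is injective on $\operatorname{Griff}^2$ would give $\operatorname{Griff}^2(J)\cong\mathbb Q$.

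### Method

The use of horizontality to bound normal functions goes back to Griffiths, Green [Gr], Voisin and Nori [N2]. Their arguments prove exactness of a Koszul complex. Here the complex is not exact, because the Ceresa class exists, and we do not compute its cohomology.

We show instead that solutions of the horizontality equation cannot ramify along any divisor in the moduli space $\mathcal M_g^{ct}$ of curves of compact type. This reduces an arbitrary cover to one where the theorems of Johnson and Putman apply. The geometric input is Lemma 3.1, on canonical curves.

## 2. Notation and quoted results

### 2.1. Hodge theory

Let $\mathbb W$ be a polarizable variation of weight $w$ on a smooth variety $B$, with Hodge bundles $F^r\subset\mathcal W$. We use the following results [De, S1, S2].

**(H1)** $H^1(B,\mathbb W)$ has a functorial mixed Hodge structure with weights $\ge w+1$. Suppose $\bar B$ is a normal crossing compactification and the local monodromies are unipotent. Then $F^rH^1$ is the first hypercohomology of the complex of canonical extensions
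$$F^r\to\Omega^1_{\bar B}(\log)\otimes F^{r-1}\to\Omega^2_{\bar B}(\log)\otimes F^{r-2}\to\cdots .$$

**(H2)** $H^0(B,\mathbb W)$ is a sub-Hodge structure of each fibre, with constant Hodge decomposition.

**(H3)** For $w<0$, admissible normal functions fit in an exact sequence
$$0\to\operatorname{Ext}^1_{MHS}(\mathbb Q,H^0(B,\mathbb W))\to\operatorname{Ext}^1_{\rm adm}(\mathbb Q,\mathbb W)\to\operatorname{Hom}_{MHS}(\mathbb Q,H^1(B,\mathbb W))\to0 .$$
Families of homologically trivial cycles, and of higher Chow cycles, define admissible normal functions. The Hodge bundles of an admissible variation extend to its canonical extension.

### 2.2. Mapping class groups

Let $\mathcal I_g$ be the Torelli group. Let $\mathcal K_g$ be the subgroup generated by separating twists, which is the kernel of the Johnson homomorphism [Jo].

**(T)** *Let $g\ge3$, and let $\Gamma\supset\mathcal K_g$ have finite index in $\Gamma_g$. Then $H^1(\Gamma,V_\lambda)=H^1(\Gamma_g,V_\lambda)$. This group is zero unless $\lambda=(1^3)$, when it is spanned by the nonzero class of the Ceresa normal function.*

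For $\Gamma=\Gamma_g$ see [Ha]. In general, the image $L$ of $\Gamma$ in $Sp_{2g}(\mathbb Z)$ has $H^1(L,V_\lambda)=0$ by Raghunathan's theorem (see [Ha, §5]). Also $H_1(\Gamma\cap\mathcal I_g,\mathbb Q)=V_{(1^3)}$ by [Pu, Theorem B]. So $H^1(\Gamma,V_\lambda)$ injects into $\operatorname{Hom}_L(V_{(1^3)},V_\lambda)$. Since restriction from $\Gamma_g$ to $\Gamma$ is injective, (T) follows.

### 2.3. The period map

Choose a symplectic basis of the homology of $C$. Then $H^1(C,\mathbb C)=E\oplus E^*$, where $E=H^0(C,K)$ and $E^*$ is the space of classes with zero $a$-periods. Accordingly
$$\mathfrak{sp}_{2g}=\mathfrak p^+\oplus\mathfrak{gl}(E)\oplus\mathfrak p^-,\qquad \mathfrak p^+=S^2E,\qquad \mathfrak p^-=S^2E^*\subset\operatorname{Hom}(E,E^*).$$
Let $h$ act by $1$ on $E$ and by $-1$ on $E^*$. Write $V_\lambda\otimes\mathbb C=\bigoplus_{a=0}^{|\lambda|}V^a$, where $h$ acts on $V^a$ by $2a-|\lambda|$. The vectors killed by $\mathfrak p^-$ form $V^0$, and those killed by $\mathfrak p^+$ form $V^{|\lambda|}$.

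For $x\in C$, let $e(x)\in E^*$ be evaluation at $x$ in a local coordinate. Cotangent vectors to $\mathcal M_g$ are quadratic differentials, and the codifferential of the period map is multiplication $S^2E\to H^0(K^2)$. So the image of the differential is
$$\mathfrak t(C)=\operatorname{span}\{e(x)^2:x\in C\}\subset\mathfrak p^- .$$
If $C$ is not hyperelliptic, then $\mathfrak t(C)=H^0(K^2)^*$. For a general curve of genus $1$, $2$ or $3$ we have $\mathfrak t(C)=\mathfrak p^-$.

On a small polydisc in $\mathcal M_g^{ct}$, the Hodge filtration is $F^r=\exp(Y)\bigoplus_{a\ge r}V^a$. Here $Y$ is the $\mathfrak p^-$-valued function given by the period matrix minus its value at the centre. Write a section of $\mathcal V_\lambda$ as $\phi=\exp(Y)\sum\phi^a$. Since $\mathfrak p^-$ is abelian, the condition $\nabla\phi\in\Omega^1\otimes F^{r-1}$ becomes
$$d\phi^{a-1}+dY\cdot\phi^a=0\qquad(a\le r-1).\tag{1}$$

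## 3. An infinitesimal lemma

A nondegenerate $\xi\in\mathfrak p^-$ has an inverse $\xi^{-1}\in\mathfrak p^+$, and $(\xi^{-1},h,\xi)$ is an $\mathfrak{sl}_2$-triple.

**Lemma 3.1.** *Let $C$ be non-hyperelliptic of genus $g\ge4$, and let $\mathfrak t'\subset\mathfrak t(C)$ be any hyperplane. Then no nonzero quadratic form on $\mathfrak p^+$ vanishes on $\xi^{-1}$ for all nondegenerate $\xi\in\mathfrak t'$.*

*Proof.* Write $\mathfrak t'=q^\perp$ with $0\ne q\in H^0(K^2)$. Suppose $Q$ vanishes on all these inverses, and write $Q(\,,)$ for its polarization.

Choose $x_1,\dots,x_g\in C$ such that $q(x_i)\ne0$ and the $e(x_i)$ form a basis of $E^*$. Let $\omega_1,\dots,\omega_g$ be the dual basis. The element $\xi=\sum s_i^{-1}e(x_i)^2$ has inverse $\sum s_i\omega_i^2$. It lies in $\mathfrak t'$ exactly when
$$\sum_i q(x_i)\prod_{k\ne i}s_k=0 .$$
This polynomial is irreducible, since it defines the Cremona transform of a hyperplane with nonzero coefficients. Its degree is $g-1\ge3$. Therefore $Q$ vanishes on the span of the $\omega_i^2$. In particular $Q(\omega_1^2,\omega_2^2)=0$.

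Fix $x_3,\dots,x_g$ and vary $x_1,x_2$. Up to scalars, $(\omega_1,\omega_2)$ runs through a dense set of pairs in the pencil $H^0(K-x_3-\dots-x_g)$. By continuity,
$$Q(\omega^2,\omega'^2)=0\tag{2}$$
whenever $\omega$ and $\omega'$ have $g-2$ common zeros that are linearly independent in the canonical embedding.

Now fix a general $\omega$. It has $2g-2$ distinct zeros, any $g-1$ of which are independent by the general position theorem. For a set $I$ of these zeros, let $E_I\subset E$ be the space of forms vanishing on $I$. By (2), the quadratic form $\omega'\mapsto Q(\omega^2,\omega'^2)$ vanishes on $E_I$ when $|I|=g-2$.

If $|I|\le g-3$, then $E_I$ contains at least three distinct hyperplanes $E_{I\cup\{x\}}$. A quadratic form vanishing on three distinct hyperplanes is zero. By descending induction on $|I|$, our form vanishes on $E$. So (2) holds for all $\omega,\omega'$. Squares span $S^2E$, hence $Q=0$. ∎

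**Corollary 3.2.** *Let $0\neq u\in V_\lambda\otimes\mathbb C$ have $h$-weight $m\ge-1$. Assume one of the following:*

*(a) $C$ is non-hyperelliptic of genus $\ge4$, and $u$ is killed by a hyperplane of $\mathfrak t(C)$;*

*(b) $C$ is a general curve of genus $\ge1$, and $u$ is killed by $\mathfrak t(C)$.*

*Then $m=-|\lambda|$. In particular $m\le0$, $|\lambda|\le1$ and $\mathfrak p^-u=0$.*

*Proof.* (a) For each nondegenerate $\xi$ in the hyperplane, $u$ is a lowest weight vector for $(\xi^{-1},h,\xi)$. Hence $m\le0$ and $(\xi^{-1})^{1-m}u=0$. By Lemma 3.1 the elements $(\xi^{-1})^2$ span $S^2\mathfrak p^+$, and so the elements $\xi^{-1}$ span $\mathfrak p^+$.

If $m=0$, then $\mathfrak p^+u=0$, so $|\lambda|=0$. If $m=-1$, then $\xi^{-1}u$ is a nonzero vector of weight $1$ killed by $\mathfrak p^+$, so $|\lambda|=1$.

(b) For $g\ge4$ use (a). For $g\le3$ we have $\mathfrak t(C)=\mathfrak p^-$. ∎

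For $g\ge4$ the hyperelliptic locus has codimension $g-2\ge2$. So (a) applies to the tangent space at a general point of any divisor in $\mathcal M_g$.

**Corollary 3.3.** *Let $g\ge4$ and $\lambda\ne0$. Let $M\to\mathcal M_g$ be finite étale, and let $U\subset M$ be dense and Zariski open. Then $H^i(M,\mathbb V_\lambda)\to H^i(U,\mathbb V_\lambda)$ is bijective for $i=1$ and injective for $i=2$.*

*Proof.* Removing a subset of codimension $\ge2$ does not change these groups. By the Gysin sequence, it suffices to show that $H^0(S,\mathbb V_\lambda)=0$ for each smooth locally closed divisor $S$.

If not, (H2) gives a nonzero flat section on $S$ of Hodge type $(a,b)$ with $a\ge b$. Its class in $F^a/F^{a+1}$ has $h$-weight $\ge0$ and is killed by the tangent space of $S$. This contradicts Corollary 3.2(a). ∎

## 4. Horizontal sections do not ramify

Let $S\subset\mathcal M_g^{ct}$ be an irreducible divisor, possibly a boundary divisor. Let $W$ be a small polydisc in the universal deformation space of a general point of $S$, with a coordinate $t$ defining $S$.

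**Proposition 4.1.** *Let $g\ge4$, $r\ge2$ and $2r\ge|\lambda|+1$. Let $\phi=t^\alpha\psi$, where $\alpha\notin\mathbb Z$ and $\psi$ is a holomorphic section of $\mathcal V_\lambda$ on $W$. If $\nabla\phi\in\Omega^1\otimes F^{r-1}$ away from $S$, then $\psi$ is a section of $F^r$.*

*Proof.* Suppose not. Discard the components $\phi^a$ with $a\ge r$, which do not occur in (1). Increase $\alpha$ by an integer so that the remaining $\psi^a$ do not all vanish on $S$.

The coefficient of $t^{\alpha-1}dt$ in (1) shows that $\psi^a|_S=0$ for $a\le r-2$. Hence
$$u=\psi^{r-1}|_S\ne0 .$$
The tangential part of (1) for $a=r-1$, at order $t^\alpha$, then gives
$$d(Y|_S)\cdot u=0.\tag{3}$$
The $h$-weight of $u$ is $2r-2-|\lambda|\ge-1$. It suffices to find a nonzero vector of $V^{r-1}$ killed by $\mathfrak p^-$, since this forces $r=1$. If $S$ meets $\mathcal M_g$, then (3) and Corollary 3.2(a) provide one.

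So let $S$ parametrize curves $C_1\cup C_2$ of genera $g_1,g_2\geq 1$. Use a symplectic basis adapted to this splitting, and write $E_i,h_i,\mathfrak p_i^-,e_i$ for the objects attached to $C_i$.

*First order.* By (3), $u$ is killed by $\mathfrak t(C_1)$ and $\mathfrak t(C_2)$. So is each of its $(h_1,h_2)$-weight components. Apply Corollary 3.2(b) to the irreducible summands of $V_\lambda$ under each factor $Sp_{2g_i}$. Both weights of a nonzero component are $\le0$, and their sum is $\ge-1$. So they are $(0,0)$, $(0,-1)$ or $(-1,0)$. The corollary also shows that each component is killed by $\mathfrak p_1^-\oplus\mathfrak p_2^-$, and is $Sp_{2g_i}$-invariant if its $h_i$-weight is zero.

*Second order.* Fix general $C_1,C_2$, and restrict to the family obtained by plumbing $(z-x)(w-y)=t$. Here $x\in C_1$ and $y\in C_2$ vary in coordinate discs. We may take this $t$ as the equation of $S$, since a change of equation only multiplies $u$ by a unit. The expansion of the period matrix [Fay, Ch. III; Ya] is
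$$Y=Y_0+tX+O(t^2),\qquad X\equiv c\,e_1(x)e_2(y)\pmod{\mathfrak p_1^-\oplus\mathfrak p_2^-},$$
with $Y_0$ constant and $c\ne0$. Differentiating (1) gives $dY\wedge d\phi^{r-1}=0$. The coefficients of $t^\alpha dt\wedge dx$ and $t^\alpha dt\wedge dy$ give
$$X\,\partial_xu=\alpha(\partial_xX)u,\qquad X\,\partial_yu=\alpha(\partial_yX)u.\tag{4}$$
The part of $X$ in $\mathfrak p_1^-\oplus\mathfrak p_2^-$ contributes nothing, so each weight component of $u$ satisfies (4). Replace $u$ by a nonzero component, and number the curves so that its $h_1$-weight is $0$.

Let $N$ be the space of $Sp_{2g_1}$-invariant vectors that are killed by $\mathfrak p_2^-$ and have the same $h_2$-weight as $u$. The action of $E_1^*\otimes E_2^*\subset\mathfrak p^-$ gives a map
$$E_1^*\otimes E_2^*\otimes N\to V_\lambda\otimes\mathbb C$$
which is $GL(E_1)\times GL(E_2)$-equivariant. Its kernel is therefore $E_1^*\otimes R$ for a $GL(E_2)$-submodule $R\subset E_2^*\otimes N$. We must show that $E_2^*\otimes u\subset R$.

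Write $e=e_2(y)$, and use primes for derivatives in $y$. If $g_1\ge2$, then $e_1$ and $\partial_xe_1$ are generically independent. So (4) gives
$$e\otimes u\in R\quad\text{if }g_1\ge2,\tag{5}$$
$$e\otimes u'-\alpha\,e'\otimes u\in R.\tag{6}$$

If the weight of $u$ is $(0,0)$, we may assume $g_1\ge2$. Then $R=E_2^*\otimes N_0$ for a subspace $N_0$, and (5) suffices. Relation (5) also suffices if $g_2=1$.

It remains to treat weight $(0,-1)$ with $g_2\ge2$. Here $N=E_2^*\otimes M$ for a multiplicity space $M$. The submodule $R$ is an intersection of kernels of maps from $E_2^*\otimes E_2^*\otimes M$ to $S^2E_2^*$ or to $\wedge^2E_2^*$, each given by a linear form on $M$. Such a linear form sends $u$ to an $E_2^*$-valued function $v$. We show that $v=0$ in both cases.

*Symmetric case.* By (6), $ev'=\alpha e'v$ in $S^2E_2^*$. Since $e,e'$ are independent, $v=fe$ for a function $f$. Then $f'e=(\alpha-1)fe'$, so $f=0$.

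*Alternating case.* By (6), $e\wedge v'=\alpha\,e'\wedge v$. We claim again that $v=fe$. If $g_1\ge2$, this is (5). Otherwise $g_2\ge3$, so $e,e',e''$ are generically independent. Wedging the equation with $e$ shows that $v=fe+ke'$. The coefficient of $e\wedge e''$ in the equation then gives $k=0$, which proves the claim. Substituting $v=fe$ gives $(1+\alpha)f\,e\wedge e'=0$, so $f=0$.

Thus $\mathfrak p^-u=0$, as required. ∎

## 5. Proof of Theorem A

Write $\mathbb V=\mathbb V_\lambda$, with $\lambda\ne0$.

**Reduction.** Pullback on $H^1(-,\mathbb V)$ is an injective morphism of mixed Hodge structures in each of three situations:

- restriction to a dense open subset;
- passage to a finite étale cover;
- restriction to a general linear section of dimension $3g-3$.

In the first and third, the map on fundamental groups is surjective. We may therefore assume that $B$ is a connected finite étale Galois cover, with group $G$, of a dense open subscheme $U\subset\mathcal M_g$. We may also assume that $B$ carries a level 3 structure, so that local monodromies are unipotent.

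The monodromy group of $B$ has finite index in $Sp_{2g}(\mathbb Z)$. Hence $\mathbb V_{\mathbb C}$ is irreducible on $B$.

Let $G_0\subset G$ be the normal subgroup generated by the meridians of the divisors of $\mathcal M_g^{ct}$ outside $U$. Meridians are taken in the polydiscs $W$ of §4. Killing the interior meridians in $\pi_1(U)$ gives $\Gamma_g$, and the boundary meridians map to separating twists. So $B/G_0$ is a dense open subset of the étale cover of $\mathcal M_g$ attached to a finite index subgroup $\Gamma\supset\mathcal K_g$. By Corollary 3.3 and (T),
$$H^1(B,\mathbb V)^{G_0}=H^1(\Gamma,V_\lambda)=H^1(\mathcal M_g,\mathbb V).\tag{7}$$

**Claim.** *If $r\ge2$ and $2r\ge|\lambda|+1$, then $G_0$ acts trivially on $F^rH^1(B,\mathbb V_{\mathbb C})$.*

Let $\sigma\in G$ be a meridian, of order $n$. Let $c\in F^rH^1$ satisfy $\sigma^*c=\chi c$ with $\chi\ne1$. We must show that $c=0$.

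Let $W'\to W$ be the cover $s^n=t$. The complement of $\{s=0\}$ in $W'$ maps to $B$ by a local isomorphism, and $\sigma$ acts on it by rotating $s$. Choose a $G$-equivariant normal crossing compactification $\bar B$. Since $W$ is centred at a general point of $S$, the map extends to $W'\to\bar B$.

By (H1), and because $W'$ is Stein, the pullback of $c$ is represented by a closed logarithmic 1-form $\eta$ with values in $F^{r-1}$. This form is well defined modulo $\nabla F^r$. By averaging, we may assume $\sigma^*\eta=\chi\eta$. Since $\sigma$ acts trivially on residues, $\eta$ is holomorphic.

Thus $\eta=\nabla\phi$, with $\phi$ holomorphic on $W'$ and $\sigma^*\phi=\chi\phi$. Such a $\phi$ has the form $t^\alpha\psi$ with $\alpha\notin\mathbb Z$. By Proposition 4.1, $\phi\in F^r$. So the class $c$, in the hypercohomology of the filtered complex, vanishes on some ball in $B$.

Now cover $B$ by balls $B_i$, including this one, and represent $c$ by a Čech cocycle $(\nabla\phi_i,f_{ij})$ with $f_{ij}\in F^r$. The flat sections
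$$v_{ij}=\phi_i-\phi_j-f_{ij}$$
represent $\pm c$ in $H^1(B,\mathbb V_{\mathbb C})$. One of the $\phi_i$ is congruent modulo $F^r$ to a flat section $w_i$. By the identity theorem and connectedness, all of them are.

Then $v_{ij}-w_i+w_j$ is a local flat section lying in $F^r$. Such sections form a sub-local system of $\mathbb V_{\mathbb C}$. It is proper because $r\ge1$, so it is zero. Hence $c=0$, which proves the claim.

**Conclusion.** For $|\lambda|\ge2$, take $r=\lceil(|\lambda|+1)/2\rceil$. All weights of $H^1(B,\mathbb V)$ are at least $2r-1$, so $H^1=F^r+\overline{F^r}$. The action of $G_0$ is defined over $\mathbb Q$, so the claim shows that it is trivial. Now (7) gives (a).

For $\lambda=(1)$, take $r=2$. The claim and (7) give $F^2H^1(B,\mathbb H)=0$. A mixed Hodge structure with weights $\ge2$ and $F^2=0$ is pure of type $(1,1)$. This gives (b). ∎

For the Corollary, take $B$ to be the quotient of Teichmüller space by a torsion-free finite index subgroup of $\Gamma$.

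## 6. Proof of Theorem B

We may assume that $C$ lies on no proper closed subvariety of $\mathcal M_g$ defined over $\bar{\mathbb Q}$, and that its Mumford–Tate group is $GSp_{2g}$. Let $X=C^n$ or $X=J$. By the invariant theory of the symplectic group, all Hodge classes on $X$ are polynomials in divisor classes. So it suffices to consider $z\in CH^p(X,m)$ with zero Betti class. Its Deligne class lies in
$$\operatorname{Ext}^1_{MHS}\big(\mathbb Q,H^{2p-m-1}(X)(p)\big).$$

Spread $(C,z)$ over a smooth $\bar{\mathbb Q}$-variety $B$. The classifying map $B\to\mathcal M_g$ is dominant. Decompose $H^{2p-m-1}(X)(p)$ into summands $V_\lambda(k)$, each of weight $-m-1$. Each component of the class of $z$ is the value at $C$ of an admissible normal function on $B$.

For $\lambda\ne0$, (H3) shows that this normal function is determined by a Hodge class in $H^1(B,\mathbb V_\lambda(k))$. The Ceresa class has type $(2,2)$ in $H^1(B,\mathbb V_{(1^3)})$. So by Theorem A, only three kinds of components can be nonzero:

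1. $\lambda=0$;
2. $\lambda=(1)$ and $m=0$, where the component is an element of $\operatorname{Pic}^0(C)\otimes\mathbb Q$;
3. $\lambda=(1^3)$ and $m=0$, where the component is a rational multiple of the primitive Ceresa invariant.

For (b), note that $H^{2p-1}(J)$ contains no trivial summand. Its summands of the other two kinds are $\theta^{p-1}H^1$ and $\theta^{p-2}H^3_{\rm prim}$. The second is nonzero exactly when $2\le p\le g-1$. The primitive component of the invariant of $p_2$ is a nonzero multiple of the primitive Ceresa invariant, which is nonzero for very general $C$ [Ce]. Finally, $\theta^{p-1}H^1$ is the largest sub-Hodge structure of level one. This proves (b).

For (a), let $\mathcal R(C^n)\subset CH^*(C^n)$ be the subring generated by divisors. It is generated by diagonals and by divisors pulled back from the factors. So these subrings are stable under pullback and pushforward along projections. Every $Sp_{2g}$-equivariant map between cohomology groups of powers of $C$ is induced by a correspondence in $\mathcal R$.

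The Gross–Schoen cycle [GS] lies in $\mathcal R(C^3)$. Its $V_{(1^3)}$-component is a nonzero multiple of the primitive Ceresa invariant [CG]. Applying correspondences to this cycle and to $\operatorname{Pic}^0(C)$, we realize every component of the second or third kind by an element of $\mathcal R(C^n)$.

For the first kind, choose $y_i,y_i^\vee\in\mathcal R(C^n)$ representing dual bases of the invariant cohomology. Let $f:C^n\to\operatorname{Spec}\mathbb C$ be the structure map. The invariant component of $z$ is the class of $\sum_i y_i\cdot f^*f_*(z\cdot y_i^\vee)$. This proves (a). ∎

## 7. Proof of Theorem C

In §§7.1–7.5 we assume $g\ge5$ and put $\mathbb P=\mathbb V_{(1^4)}$.

### 7.1. A nonzero class

Let $Z$ be the pushforward of the universal curve to the universal Jacobian $\mathcal J$ under $x\mapsto(2g-2)x-K$. Use the relative Beauville decomposition and Fourier transform [DM], and let $z\in CH^3(\mathcal J)$ be the Fourier transform of $Z_{(2)}$. On each fibre, $z$ is algebraically equivalent to $(2g-2)^4p_3$.

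The cohomology class of $z$ lies in the Leray summand $H^2(\mathcal M_g,\wedge^4\mathbb H)$. Let $\zeta\in H^2(\mathcal M_g,\mathbb P)$ be its primitive part.

**Lemma 7.1.** *The class $\zeta$ is nonzero on every dense open subset of $\mathcal M_g$.*

*Proof.* By Corollary 3.3, it suffices to show $\zeta\ne0$. As in Ceresa's argument, we degenerate to compact type, over which $Z$ extends.

Take a chain $C_1\cup A\cup A'\cup C_2$, where $A,A'$ are elliptic curves glued at their origins and $C_1,C_2$ have genera $g_1=1$, $g_2=g-3$. Attach $C_1$ at $u\in A\setminus0$ and $C_2$ at $u'\in A'\setminus0$. Let $u,u'$ run around homologically nontrivial loops $\ell,\ell'$. Plumbing in flat coordinates deforms this torus of curves into $\mathcal M_g$. So it suffices to evaluate $\zeta$ on the torus, over which the Jacobian is constant.

Put $\mu_i=g_i/(g-1)$, and twist $(2g-2)x-K$ to multidegree zero. For $x\in A$, its component in $A$ is $(2g-2)x-2g_1u$, and the same holds for $A'$ with $g_2$ and $u'$. So, up to constants and the factor $2g-2$, the images of $C_1$ and $C_2$ are translated by
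$$\big((1-\mu_1)u,\,-\mu_2u'\big)\qquad\text{and}\qquad\big(-\mu_1u,\,(1-\mu_2)u'\big).$$
The components $A,A'$ sweep out the zero class in $H_4(J)=\wedge^4H_1(J)$, since $[A]\wedge\ell=[A']\wedge\ell'=0$. So the class swept out by $Z$ is a nonzero multiple of
$$\big((\mu_1\mu_2-\mu_2)[C_1]+(\mu_1\mu_2-\mu_1)[C_2]\big)\wedge\ell\wedge\ell' .$$
Its primitive part is the value of $\zeta$ on the torus.

If this part vanishes, the class equals $[C]\wedge\beta$ for some $\beta\in\wedge^2H_1(J)$. By averaging under $-1_A$ and $-1_{A'}$, we may take $\beta\in H_1(A)\otimes H_1(A')$. Then $[C]\wedge\beta=([C_1]+[C_2])\wedge\beta$, which forces $\mu_1=\mu_2$. This is false for $g\ge5$. ∎

### 7.2. A factorization

Suppose that $C_{(2)}$ is algebraically trivial on the geometric generic Jacobian. Then there are:

- a finite étale cover $\pi:B\to U$ of a dense open subscheme of $\mathcal M_g$;
- a smooth family of connected projective curves $\mathcal Y\to B$ with sections $y_0,y_1$;
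- a cycle $\Xi\in CH^3(\mathcal Y\times_B\mathcal J_B)$ with $z=y_1^*\Xi-y_0^*\Xi$.

Let $\mathbb D_B$ be the variation $H_1(\mathcal Y_b)$. The class of $\Xi$ has a component in
$$H^2(\mathcal Y,\mathbb P)=H^2(B,\mathbb P)\oplus H^1(B,\mathbb D_B^*\otimes\mathbb P).$$
The splitting is given by $y_0$, and the third Leray summand $H^0(B,\mathbb P)$ is zero. The map $y_1^*-y_0^*$ kills the first summand. On the second it is, up to sign, cup product with the class of the section $y_1-y_0$ of the Jacobian of $\mathcal Y$.

Put $\mathbb D=\pi_*\mathbb D_B$, which is the first homology of an abelian scheme over $U$. Taking traces gives
$$\zeta|_U=\gamma\cup a .\tag{8}$$
Here $a\in H^1(U,\mathbb D)$ is the class of a section of this abelian scheme, and $\gamma\in H^1(U,\mathbb D^*\otimes\mathbb P(3))$ is a Hodge class. By (H3), $\gamma$ is the class of an admissible extension
$$0\to\mathbb P(3)\to\mathbb L\to\mathbb D\to0 .$$

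By semisimplicity [De], $\mathbb D_{\mathbb C}$ is a sum of irreducible local systems $\mathbb D_i$, and (8) reads $\zeta|_U=\sum\gamma_i\cup a_i$. Fix $i$ with $\gamma_i\ne0$. We will show that $a_i=0$, contradicting Lemma 7.1.

Let $\mathbb L_i\subset\mathbb L_{\mathbb C}$ be the preimage of $\mathbb D_i$. The Hodge types of $\mathbb D$ are $(-1,0)$ and $(0,-1)$. So a flat section $\varepsilon$ of $\mathbb L_{\mathbb C}$ can locally be written as $\phi+\varepsilon'$, with $\phi\in\mathcal P$ and $\varepsilon'\in F^{-1}\mathcal L$. By transversality, $\nabla\phi\in\Omega^1\otimes F^1\mathcal P$. Put
$$v(\varepsilon)=\varepsilon \bmod F^{-2}\ \in\ \mathcal L/F^{-2}=\mathcal P/F^1=\wedge^4E^* .$$

The kernel of $\varepsilon\mapsto v(\varepsilon)$ is a sub-local system that meets the irreducible system $\mathbb P_{\mathbb C}$ trivially. As $\mathbb L_i$ is a nonsplit extension of irreducible systems, **$v$ is injective on $\mathbb L_i$.**

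By (1), $dv=-dY\cdot\phi^1$. For $x\in C$, the vector $e(x)^2\cdot\phi^1$ is divisible by $e(x)$. Regarding $dv$ as a quadratic differential with values in $\wedge^4E^*$, we obtain
$$e(x)\wedge dv(x)=0\qquad\text{for all }x\in C.\tag{9}$$

### 7.3. Extension to $\mathcal M_g$

Let $S=\{t=0\}$ be a divisor in $\mathcal M_g$, with local coordinates $t,s_1,s_2,\dots$ at a general point. By admissibility,
$$v=\sum_\beta t^\beta v_\beta(s,\log t).$$
The rational exponents $\beta$ are bounded below and have bounded denominators. Each $v_\beta$ is polynomial in $\log t$.

The vectors $e(x)$ span $E^*$, and $g\ge5$. So the linear map sending $w\in\wedge^4E^*$ to $x\mapsto dt(x)\,e(x)\wedge w$ is injective. Applying a holomorphic left inverse to (9) gives
$$\partial_tv=\sum_kA_k\,\partial_{s_k}v$$
with holomorphic matrices $A_k$. Thus $(\beta+\partial/\partial\log t)\,v_\beta$ is a linear expression in the $s$-derivatives of $v_{\beta-1},v_{\beta-2},\dots$.

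For $\beta\ne0$ the operator $\beta+\partial/\partial\log t$ is invertible on polynomials. By induction, $v_\beta=0$ unless $\beta\in\mathbb Z_{\ge0}$. The equation for $\beta=0$ shows that $v_0$ is independent of $\log t$, and by induction so are all $v_\beta$.

So $v$ is single valued. By injectivity, the meridian of $S$ acts trivially on $\mathbb L_i$. Therefore $\mathbb D_i$ comes from an irreducible representation $D_i$ of $\Gamma_g$.

### 7.4. Nonseparating twists act unipotently

Suppose that a nonseparating twist has an eigenvalue different from $1$ on $\mathbb L_i$. Work near a general irreducible one-nodal curve. Nearby curves are obtained from a curve $C'$ of genus $g-1$ by plumbing $(z-x)(w-y)=t$.

Take the vanishing cycle as the first $a$-cycle, and trivialize $E^*$ by the basis $b_1,\dots,b_g$ dual to the normalized differentials. An eigenvector gives a solution $v=t^\alpha\psi$ of (9), with $\alpha\notin\mathbb Z$, $\psi$ holomorphic, and
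$$0\ne\psi|_{t=0}=v_4+b_1\wedge v_3,\qquad v_k\in\wedge^kH^0(C',K)^* .$$
On the nodal curve, the evaluation vector at $z$ is $\omega_1(z)b_1+e(z)$. Here $e$ now refers to $C'$, and $\omega_1$ has a simple pole at $x$.

Logarithmic 1-forms on moduli correspond to sections of the square of the dualizing sheaf. Regluing around $x$ by the vector fields $\partial_z$ and $(z-x)\partial_z$ gives the deformations $\partial_x$ and $t\partial_t$. The pairing with a quadratic differential is the residue at $x$. So, up to a nonzero constant, $t^{-\alpha}dv$ restricts at $t=0$ to $Q_4+b_1\wedge Q_3$, where
$$Q_k=\Big(\frac{\alpha v_k}{(z-x)^2}+\frac{\partial_xv_k}{z-x}+O(1)\Big)dz^2 .$$
Moreover $Q_k=0$ if $v_k$ vanishes identically.

The $b_1$-component of (9) is $\omega_1Q_4=e\wedge Q_3$. The triple pole at $x$ gives $v_4=0$, so $e\wedge Q_3=0$. The double and simple poles now give
$$e(x)\wedge v_3=0,\qquad \alpha\,e'(x)\wedge v_3+e(x)\wedge\partial_xv_3=0 .$$
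Differentiating the first equation and subtracting gives $(\alpha-1)\,e'(x)\wedge v_3=0$.

The same holds at $y$. So the 3-vector $v_3$ is killed by wedging with each of $e(x),e'(x),e(y),e'(y)$. These four vectors are generically independent, because $C'$ has genus at least $4$. Hence $v_3=0$, a contradiction.

### 7.5. The representation $D_i$

For a nonseparating curve $c$, let $N_c=T_c-1$, acting on $D_i$. Let $c'$ be a nonseparating curve disjoint from $c$. Both $T_c$ and $T_cT_{c'}$ arise as local monodromies along algebraic arcs in $U$.

A local monodromy $M$ of an abelian scheme satisfies $(M^n-1)^2=0$ for some $n\ge1$. By §7.4, $T_c$ and $T_cT_{c'}$ are unipotent on $D_i$. So both satisfy $(M-1)^2=0$, which gives
$$N_c^2=0,\qquad N_cN_{c'}=0 .\tag{10}$$

**Lemma 7.2.** *An irreducible complex representation $D$ of $\Gamma_g$ satisfying (10) is trivial or isomorphic to $H_1(C,\mathbb C)$.*

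*Proof.* Assume $D$ is nontrivial. The group $\Gamma_g$ is generated by the twists about the $2g+1$ Humphries curves [FM]. Any two of these curves meet at most once, and their intersection graph is a tree.

Let $c$ be a leaf, with neighbour $d$. The braid relation gives
$$\Phi:=N_c+N_cN_dN_c=N_d+N_dN_cN_d .$$
By (10), the first expression kills $\operatorname{im}N_{c'}$ for every Humphries curve $c'\ne d$. The second kills $\operatorname{im}N_d$. These images span a nonzero subrepresentation, so $\Phi=0$. By conjugation, $N_cN_dN_c=-N_c$ for any two curves meeting once.

Orient the curves and choose a root of the tree. At the root $c$, choose $0\ne w_c\in\operatorname{im}N_c$. For each child $d$ of a vertex $c$, put $w_d=\langle c,d\rangle N_dw_c$. The relations above give
$$N_dw_c=\langle c,d\rangle w_d$$
for all Humphries curves $c,d$.

So $D$ is a quotient of the vector space with basis these curves, on which the generators act by the Picard–Lefschetz formulas. That space maps onto $H_1(C,\mathbb C)$, and the generators act trivially on the kernel. The lemma follows. ∎

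By (T) and Lemma 7.2, $H^1(\Gamma_g,D_i)=0$. The rational class of a section of an abelian scheme vanishes on a punctured disc, because the component group of the Néron model is finite. So $a_i$ vanishes on the meridians of all divisors in $\mathcal M_g\setminus U$, and therefore comes from $H^1(\Gamma_g,D_i)$. Hence $a_i=0$.

This contradicts (8) and Lemma 7.1. So **$C_{(2)}$ is not algebraically trivial for very general $C$ of genus $g\ge5$.**

### 7.6. Polishchuk's conjecture in levels at most two

The map $R_g\to A(J)$ preserves levels and is $\mathfrak{sl}_2$-equivariant. By [P1] and [Mo, §2], the graded pieces of $R_g$ are as follows.

- Level $0$ is irreducible, generated by $1$.
- Level $1$ is zero for $g\le 2$, and irreducible with generator $x_2$ for $g\ge3$.
- Level $2$ is zero for $g\le4$. For $g\ge5$ it contains a copy of $\operatorname{Sym}^{g-4}$ generated by $x_3$. This is all of level 2 when $g=5$. For $g\ge6$ there is one further summand $\operatorname{Sym}^{g-6}$, generated by $x_2^2-\kappa x_1x_3$ for some $\kappa\in\mathbb Q$.
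- For $g\le6$, all levels $\ge3$ vanish.

Within each level the irreducible summands are pairwise non-isomorphic. So it suffices to show that each listed generator has nonzero image. Ceresa's theorem and §7.5 cover $x_2$ and $x_3$.

Suppose that $g\ge6$ and $p_2^2=\kappa p_1p_3$ in $A(J)$ for very general $C$. By Fourier transform, $C_{(1)}*C_{(1)}$ is a multiple of $C_{(0)}*C_{(2)}$. Specialize to a curve of compact type with two general genus 3 components $C_1,C_2$, and push forward to $J(C_1)\times J(C_2)$. Level 2 vanishes in genus 3. We conclude that $(C_1)_{(1)}\times(C_2)_{(1)}$ is algebraically trivial.

We use Voisin's criterion [Vo, Theorem 0.1]. Consider a family of codimension $n$ cycles whose class lies in step $s\ge2$ of the Leray filtration. If its members are algebraically trivial, then at a general point its infinitesimal invariant lies in
$$\Omega^1\wedge\ker\big(\bar\nabla\text{ on }\Omega^{s-1}\otimes H^{n-s,n}\big).$$
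Apply this with $n=4$ and $s=2$, and project to the summand $V_{(1^3)}\boxtimes V_{(1^3)}$. The invariant is $\delta_1\otimes\delta_2$, where $\delta_i$ is the primitive Griffiths invariant of $(C_i)_{(1)}$. By Collino and Pirola [CP], $\delta_i\ne0$.

In genus 3, the $\bar\nabla$-complex computes $H^*(\mathfrak p^-,V_{(1^3)})$. By Kostant's theorem [Ko], $H^0$ and $H^1$ are irreducible $\mathfrak{gl}(E)$-modules. So $H^0$ has coefficients of type $(0,3)$, and $H^1$, which contains $\delta_i$, has coefficients of type $(1,2)$.

By the Künneth formula, $H^1$ of the product complex has coefficients only of type $(1,5)$. Hence every 1-cocycle with coefficients of type $(2,4)$ is a coboundary. Voisin's criterion then makes $\delta_1\otimes\delta_2$ a coboundary, which contradicts the Künneth formula. This completes the proof of Theorem C. ∎
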